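# Powers of a rational number modulo one leave every interval of zero entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p>q\ge2$ be coprime and let $\xi\neq0$ be real. We prove that the sequence $\xi(p/q)^n$ cannot stay modulo 1 in a closed interval of length $1/p$. This settles the boundary case of the Flatto–Lagarias–Pollington theorem for all $p,q,\xi$. We find the longest possible stay asymptotically, and we exclude every interval whose survivor shift has zero entropy. The proof combines Farey renormalization with an inequality derived from the Subspace Theorem. The inequality also shows that minimal words in rational bases have superlinear complexity, and it extends the Adamczewski–Bugeaud complexity theorem to every algebraic base.

## 1. Introduction

Unless stated otherwise, $p>q\ge 2$ are coprime and $\beta=p/q$. We write $\sigma$ for the shift, and "aperiodic" means not eventually periodic.

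### Intervals

Mahler [Ma] asked whether some $\xi>0$ satisfies $\{\xi(3/2)^n\}<1/2$ for all $n$. Flatto, Lagarias and Pollington [FLP] proved that the fractional parts of $\xi\beta^n$ cannot all lie in an interval of length less than $1/p$. For length exactly $1/p$, the same conclusion was known in the following cases:

- for a dense set of intervals [FLP];
- for almost every interval (Bugeaud [Bu]);
- for every interval when $p<q^2$ (Dubickas [D2]);
- for algebraic $\xi$ when $p>q^2$ (Dubickas [D4]).

We remove all these restrictions.

**Theorem 1.** *Let $I$ be a closed interval of length $1/p$. For every real $\xi\ne0$, we have $\xi\beta^n\notin I+\mathbb Z$ for infinitely many $n$. More precisely, as $X\to\infty$ and uniformly in $I$,*
$$\sup_{1\le|\xi|\le X}\ \min\{n\ge0:\xi\beta^n\notin I+\mathbb Z\}=(1+o(1))\frac{\log X}{\log q}.$$

For a bounded integer sequence $s$, put $\pi(s)=\frac1p\sum_{n\ge0}s_n\beta^{-n}$. The *survivor shift* of a compact interval $I$ is
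$$X_I=\{s:\ \pi(\sigma^ns)\in I\text{ for all }n\ge0\}.$$
It is a subshift on a finite alphabet. If $\xi\beta^n=x_n+y_n$ with $x_n\in\mathbb Z$ and $y_n\in I$ for all $n$, then the *carry word*
$$s_n=qx_{n+1}-px_n=py_n-qy_{n+1}\tag{1}$$
satisfies $\pi(\sigma^ns)=y_n$, so it belongs to $X_I$.

A carry word is known to be aperiodic when $\xi\ne0$. This excludes $I$ when all words of $X_I$ are eventually periodic. We exclude the whole zero-entropy range.

**Theorem 2.** *If $X_I$ has zero topological entropy, then for every real $\xi\neq0$ we have $\xi\beta^n\notin I+\mathbb Z$ for infinitely many $n$.*

Section 7 gives an example in which $X_I$ contains aperiodic words and $|I|\approx0.476$ for $\beta=3/2$.

### Complexity

Let $P_s(L)$ be the number of distinct factors of length $L$ in an infinite word $s$. Let $P_s(N,L)$ be the number of those occurring in its prefix of length $N$.

The *minimal words* of the rational base $p/q$ [AFS] are the words $(qx_{n+1}-px_n)_n$, where $x_0\ge1$ and $x_{n+1}=\lceil\beta x_n\rceil$. They are conjectured to be normal [AEV]. The best general bound has been Dubickas's [D3]:
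$$\liminf_{L\to\infty} P_s(L)/L\ge\log q/\log(p/q).$$

Stephan [St1, St3] proved superlinear complexity, with a quantitative refinement, for the carry word of $(3/2)^n$ itself. He also showed [St2] that a minimal word in base $3/2$ is not automatic if $\lim x_n(2/3)^n$ is algebraic. He left the unconditional question open.

**Theorem 3.** *Let $p,q$ be coprime integers with $|p|>q\ge2$. Let $(x_n)$ be an unbounded integer sequence such that $s_n=qx_{n+1}-px_n$ is bounded. For every $\eta\in(0,1)$,*
$$\liminf_{N\to\infty}\frac{P_s(N,\lceil\eta N\rceil)}{N}\ \ge\ \frac{\log q}{\log|p|}-\eta .$$
*In particular $P_s(L)/L\to\infty$. Thus no minimal word is Sturmian or automatic.*

Call a word $s$ over a finite alphabet **compressible** if for every $\varepsilon\in(0,1)$ there is $\eta\in(0,\varepsilon)$ such that
$$P_s(N,\lceil\eta N\rceil)\le\varepsilon N\quad\text{for infinitely many }N.$$
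If $\liminf P_s(L)/L<\infty$, then $s$ is compressible: take $\eta=1/R$ and $N=RL$ with $R$ a large integer. The words in Theorem 3 are not compressible.

**Theorem 4.** *Let $K_0$ be a number field, $v$ any place of $K_0$, and $\beta\in K_0$ with $|\beta|_v>1$. Let $s$ be a compressible word over a finite subset of $K_0$. Then $\sum_{n\ge0}s_n\beta^{-n}$, summed at $v$, either lies in $K_0$ or is transcendental.*

*This applies whenever $\liminf P_s(L)/L<\infty$. It also applies to every morphic word generated by a morphism of exponential growth.*

For words of linear complexity, this dichotomy was known for integer, Pisot and Salem bases (Adamczewski–Bugeaud [AB]). For arbitrary algebraic bases it was known for automatic words (Adamczewski–Faverjon [AF]). It was also known for Sturmian and other "echoing" words, and under related hypotheses; see Luca–Ouaknine–Worrell [LOW], Nguyen [Ng], Seo–Steiner [SS] and the references there.

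For fixed points of general Pisot substitutions, the dichotomy was conditional on the Pisot substitution conjecture (see [SS, §1]). Theorem 4 makes it unconditional and covers all primitive substitutions.

### Method and scope

The starting point is the renormalization used by Kong and Pu [KP, §5], following Allaart and Kong, to locate periodic orbits in survivor sets. A word trapped between close lexicographic bounds can be desubstituted by Farey substitutions, and the new word is trapped in the same way. We apply this to aperiodic carry words, using the substitutions in the form given by Komornik, Steiner and Zou [KSZ]. Zero entropy then forces compressibility.

To exclude compressible words, we multiply one linear form by many monomials before applying the Subspace Theorem. This device comes from Ru–Vojta [RV] and Corvaja–Zannier [CZ]. Here it gives a bound in which each distinct block of the word is charged only once, however often it occurs.

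The results are ineffective. They do not settle Mahler's question, since $X_{[0,1/2]}$ has positive entropy for $\beta=3/2$.

## 2. Few factors give a small dictionary

For a finite word $W$, let $F_L(W)$ be the number of its distinct factors of length $L$.

**Lemma 5.** *Let $\eta,\delta\in(0,1)$. There is $J=J(\eta,\delta)$ such that the following holds for all large $N$, with $L=\lceil\eta N\rceil$. Every word $W$ of length $N$ is a concatenation of at most $J$ words, each of length at most $\delta N$. The distinct words among them have total length at most $F_L(W)+L+\delta N$.*

*Proof.* Parse $W$ from the left, in the manner of Lempel and Ziv. Suppose the current position is $n$. If $n+L\le N$ and the factor of length $L$ at $n$ also occurs at an earlier position $n-d$, call $[n,n+L)$ a *copy interval* with shift $d$, and move to $n+L$. Otherwise call $n$ *literal* and move to $n+1$.

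There are at most $1/\eta$ copy intervals and at most $F_L(W)+L$ literal positions. On a copy interval, $W_m=W_{m-d}$.

Put $d_0=\lceil\delta\eta N/4\rceil$. If a copy interval has shift $d<d_0$, choose a multiple $d'$ of $d$ in $[d_0,2d_0)$. Declare the first $d'$ positions of the interval literal, and give the rest the shift $d'$. For large $N$ this adds at most $2d_0/\eta\le\delta N$ literal positions. All shifts are now at least $d_0$.

Let $f$ fix the literal positions and subtract the relevant shift elsewhere. Then $W_{f(m)}=W_m$. Moreover, $[0,N)$ splits into at most $2/\eta+1$ intervals on which $f$ is a translation.

For $t=\lceil4/(\delta\eta)\rceil$ we have $td_0\ge N$, so $f^t$ sends every position to a literal one. Split $[0,N)$ into at most $(2/\eta+1)^t$ intervals on which $f^t$ is a translation.

Now cut $[0,N)$ into *cells* at the endpoints of the images of these intervals and at the multiples of $\lfloor\delta N\rfloor$. The number of cells is bounded in terms of $\eta$ and $\delta$. Each image is a union of cells consisting of literal positions. Thus $W$ is a concatenation of boundedly many words, each written on such a cell. The cells are disjoint, which gives the bound on total length. ∎

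## 3. An inequality from the Subspace Theorem

Let $K$ be a number field, with absolute values normalized to satisfy the product formula. Let $S$ be a finite set of places containing the archimedean ones.

**Subspace Theorem** (Schmidt, Schlickewei; see [BG, Ch. 7]). *For each $w\in S$, let $L_{w,1},\dots,L_{w,n}$ be independent linear forms in $n$ variables over $K$. Let $\varepsilon>0$. The $S$-integral solutions of*
$$\prod_{w\in S}\prod_{i=1}^n|L_{w,i}(x)|_w<H(x)^{-\varepsilon},\qquad H(x)=\prod_{w\in S}\max(1,|x_1|_w,\dots,|x_n|_w),$$
*lie in finitely many proper subspaces of $K^n$.*

### Sequences

Fix integers $N_k\to\infty$. To avoid repeated passage to subsequences, fix a nonprincipal ultrafilter on the indices $k$. Limits are taken along it, and "most $k$" means a set belonging to it.

Let $\mathcal O$ be the ring of sequences $(a_k)$ in $K$ such that:

- some fixed positive integer multiplies all $a_k$ into $S$-integers;
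- $|a_k|_w\le e^{O(N_k)}$ for each $w\in S$.

We identify sequences that agree for most $k$. Then $\mathcal O$ is an integral domain containing $K$. For $a\ne0$, put
$$\nu_w(a)=\lim\frac{\log|a_k|_w}{N_k},\qquad \mathfrak n(a)=\sum_{w\in S}\nu_w(a).$$
These numbers are finite by the product formula. Put $\nu_w(0)=-\infty$. We have
$$\nu_w(ab)=\nu_w(a)+\nu_w(b),\qquad \nu_w(a+b)\le\max(\nu_w(a),\nu_w(b)),\qquad \nu_w(K^\times)=0 .$$

Let $V\subset\mathcal O$ be a finite-dimensional $K$-space, with a basis $\mathcal B_w$ chosen for each $w\in S$. Then
$$\sum_{w\in S}\ \sum_{z\in\mathcal B_w}\nu_w(z)\ge0.\tag{2}$$
To see this, take a basis $z_1,\dots,z_n$ of $V$ consisting of sequences of $S$-integers. Each $\mathcal B_w$ is given by independent linear forms in this basis. The vectors $(z_{1,k},\dots,z_{n,k})$ have height $e^{O(N_k)}$. If (2) failed, they would satisfy the inequality of the Subspace Theorem for some $\varepsilon>0$ and most $k$. Most of them would then lie in one proper subspace, contradicting the independence of the $z_i$.

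### Powers

Let $\beta\in K$ be an $S$-unit with $|\beta|_w>1$ for some $w\in S$. A *power* is an element $\gamma=(\beta^{j_k})$ with integers $j_k=O(N_k)$. Put $\deg\gamma=\lim j_k/N_k$. Then
$$\nu_w(\gamma)=\deg\gamma\cdot\log|\beta|_w,\qquad\mathfrak n(\gamma)=0.$$
Comparing exponents for most $k$ gives a total order on powers, compatible with multiplication. The degree is nondecreasing in this order.

Given finitely many powers, let $\Gamma_0$ be the group generated by them and the constant $\beta$. The quotient $\Gamma_0/\beta^{\mathbb Z}$ is finitely generated and torsion-free. Hence $\Gamma_0=\beta^{\mathbb Z}\times\Gamma$ with $\Gamma\cong\mathbb Z^\rho$ for some $\rho\ge0$. The given powers lie in the subring $K[\Gamma]\subset\mathcal O$.

If $\gamma'<\gamma$ in $\Gamma$, the difference of their exponents tends to infinity, since otherwise $\gamma/\gamma'\in\beta^{\mathbb Z}$. So in a nontrivial $K$-linear combination $g$ of distinct elements of $\Gamma$, the largest monomial dominates at every place where $|\beta|_w>1$. In particular, the elements of $\Gamma$ are linearly independent over $K$. Writing $\deg g$ for the degree of the largest monomial, we obtain
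$$\nu_w(g)=\deg g\cdot\log|\beta|_w\qquad\text{whenever }|\beta|_w>1.\tag{3}$$

**Lemma 6.** *Let $T\subset S$ be a nonempty set of places where $|\beta|_w>1$. Put $\nu_T=\sum_{w\in T}\nu_w$ and $\lambda=\sum_{w\in T}\log|\beta|_w$. Let $e_1,\dots,e_m\in\mathcal O$ be linearly independent over $K[\Gamma]$, and let $z=\sum_j g_je_j$ with $g_j\in K[\Gamma]$. If $g_i\neq0$, then*
$$\lambda\deg g_i+\nu_T(e_i)\ \le\ \nu_T(z)+\sum_{j=1}^m\mathfrak n(e_j).$$

The essential feature is that the bound does not depend on the number of monomials in the $g_j$.

*Proof.* Assume $i=1$, and let $\gamma_0$ be the largest monomial of $g_1$. Identify $\Gamma$ with $\mathbb Z^\rho$. Choose an integer $c$ so that all monomials of all $g_j$ lie in $[-c,c]^\rho$. Let $M$ and $M'$ be the sets of monomials in $[-R,R]^\rho$ and $[-R-c,R+c]^\rho$, respectively.

The elements $\gamma e_j$, with $\gamma\in M'$ and $1\le j\le m$, are linearly independent over $K$. Let $V$ be their span. For $w\notin T$, take them as the basis $\mathcal B_w$. For $w\in T$, replace $\mu\gamma_0e_1$ by $\mu z$ for each $\mu\in M$.

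The element $\mu z$ is a nonzero multiple of $\mu\gamma_0e_1$, plus terms $\gamma e_1$ with $\gamma<\mu\gamma_0$, plus terms $\gamma e_j$ with $j\ge2$. The replacement is therefore triangular and gives another basis of $V$.

Since $\mathfrak n(\gamma)=0$, inequality (2) becomes
$$|M'|\sum_j\mathfrak n(e_j)+|M|\bigl(\nu_T(z)-\nu_T(\gamma_0e_1)\bigr)\ge0 .$$
Divide by $|M|$ and let $R\to\infty$, so that $|M'|/|M|\to1$. ∎

## 4. Proofs of Theorems 3 and 4

We first prove a finite form of Theorem 3.

**Proposition 7.** *Let $p,q$ be coprime with $|p|>q\ge2$. Let $C\ge1$, $\eta\in(0,1)$ and $\varepsilon>0$. There is $N_0$ such that the following holds for $N\ge N_0$ and $L=\lceil\eta N\rceil$. If $x_0,\dots,x_N$ are integers with $|x_0|\ge2C$, and the numbers $s_n=qx_{n+1}-px_n$ satisfy $|s_n|\le C$, then*
$$N\log q\le\log|x_0|+\bigl(F_L(s_0\cdots s_{N-1})+L\bigr)\log|p|+\varepsilon N.\tag{4}$$

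*Proof.* Suppose that there are counterexamples with $N=N_k\to\infty$. We suppress the index $k$. Failure of (4) gives $|x_0|<q^N$, so $h=\lim(\log|x_0|)/N$ is finite.

Use Section 3 with $K=\mathbb Q$ and $\beta=p/q$. Let $S$ consist of $\infty$ and the primes dividing $pq$. Let $T$ be the set of primes dividing $q$, so that $\lambda=\log q$.

We have
$$x_N=\beta^N\Bigl(x_0+\frac1p\sum_{n<N}s_n\beta^{-n}\Bigr).$$
The second term in parentheses has absolute value at most $C\le|x_0|/2$. Hence $x_N\in\mathcal O$ and
$$\nu_\infty(x_N)=h+\log|\beta|.\tag{5}$$

Choose $\delta\in(0,1)$ with $2\delta\log|p|<\varepsilon$. By Lemma 5, write $s_0\cdots s_{N-1}=A_{i(1)}\cdots A_{i(J)}$, where $A_1,\dots,A_d$ are the distinct words used. We may assume that $J$, $d$ and the map $i(\cdot)$ do not depend on $k$. Put $\ell_i=\lim|A_i|/N\le\delta$. Then
$$\Lambda:=\sum_i\ell_i\le\lim\frac{F_L(s_0\cdots s_{N-1})+L}{N}+\delta.\tag{6}$$

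For a word $A=a_0\cdots a_{l-1}$, define the integer
$$c(A)=\sum_{j<l}a_jp^{\,l-1-j}q^j .$$
If $A$ occurs at position $n$, then $q^lx_{n+l}=p^lx_n+c(A)$ and $|c(A)|\le C|p|^l$. Put $b_i=c(A_i)/q^{|A_i|}$, and let $n_j=|A_{i(1)}\cdots A_{i(j)}|$. Then
$$x_N=\beta^Nx_0+\sum_{j=1}^J\beta^{N-n_j}b_{i(j)}.\tag{7}$$

For the nonzero $b_i$, and for $x_0$, we have
$$\nu_\infty(b_i)\le\ell_i\log|\beta|,\qquad \mathfrak n(b_i)\le\ell_i\log|p|,\qquad \nu_\infty(x_0)=h,\qquad\mathfrak n(x_0)\le h .$$
All these elements $e$ are integral at the primes dividing $p$. Therefore $\mathfrak n(e)-\nu_T(e)\le\nu_\infty(e)$.

Form $\Gamma$ from the powers in (7). Let $e_1,\dots,e_m$ be a maximal $\mathbb Q[\Gamma]$-independent subfamily of $x_0,b_1,\dots,b_d$. By (7) there are $Q\ne0$ and $g_1,\dots,g_m$ in $\mathbb Q[\Gamma]$ with
$$Qx_N=\sum_jg_je_j.$$

At the infinite place, (3) and (5) give an index $i$ with $g_i\ne0$ and
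$$(\deg Q+1)\log|\beta|+h\le\deg g_i\cdot\log|\beta|+\nu_\infty(e_i).$$
Since $\nu_\infty(e_i)\le h+\delta\log|\beta|$, it follows that $\deg g_i-\deg Q\ge1-\delta$.

On the other hand, $x_N$ is an integer, so $\nu_T(Qx_N)\le\deg Q\cdot\log q$. Lemma 6 now gives
$$(1-\delta)\log q\le\sum_j\mathfrak n(e_j)-\nu_T(e_i)\le\nu_\infty(e_i)+\sum_{j\ne i}\mathfrak n(e_j)\le h+\Lambda\log|p|.$$
By (6) and the choice of $\delta$, inequality (4) holds for most $k$. This is a contradiction. ∎

**Proof of Theorem 3.** Choose $C\ge1$ bounding $|s_n|$, and choose $m$ with $|x_m|\ge2C$. Apply Proposition 7 to $x_m,\dots,x_{m+N}$, and use
$$F_L(s_m\cdots s_{m+N-1})\le P_s(N,L)+m.$$
Letting $N\to\infty$ and then $\varepsilon\to0$ proves the stated inequality. Hence $s$ is not compressible, and $P_s(L)/L\to\infty$. Sturmian and automatic words have complexity $O(L)$, so they are excluded. ∎

**Proof of Theorem 4.** Suppose that $\theta=\sum s_n\beta^{-n}$ is algebraic and not in $K_0$. Let $K=K_0(\theta)$, and write $v$ also for the place of $K$ induced by the completion. Choose $S\ni v$ so that $\beta$ is an $S$-unit and the digits are $S$-integers. Put
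$$\lambda=\log|\beta|_v,\qquad\kappa=\sum_{w\in S}\log\max(1,|\beta|_w^{-1}).$$
Choose $\varepsilon\in(0,1)$ with $3\varepsilon\kappa<\lambda$.

Use compressibility and Lemma 5 with $\delta=\varepsilon$. Along a sequence $N=N_k\to\infty$, the prefix of length $N$ is $A_{i(1)}\cdots A_{i(J)}$, with a fixed pattern and $\lim\sum_i|A_i|/N\le3\varepsilon$.

For $A_i=a_0\cdots a_{l-1}$, put $b_i=\sum_{j<l}a_j\beta^{-j}$. If $b_i\ne0$, then $\mathfrak n(b_i)\le\kappa\lim|A_i|/N$. With $n_j$ now the starting position of the $j$th block,
$$\theta_N:=\sum_{n<N}s_n\beta^{-n}=\sum_j\beta^{-n_j}b_{i(j)} .$$

Form $\Gamma$ from these powers. Take a maximal $K_0[\Gamma]$-independent subfamily $e_1=1,e_2,\dots,e_m$ of $1,b_1,b_2,\dots$. It is also independent over $K[\Gamma]$. Indeed, the $e_j$ and the elements of $\Gamma$ are sequences in $K_0$, so any relation can be expanded in a basis of $K$ over $K_0$.

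Write $Q\theta_N=\sum g_je_j$ with $Q\ne0$ and all $g_j$ in $K_0[\Gamma]$. Then
$$z:=Q(\theta-\theta_N)=(\theta Q-g_1)e_1-\sum_{j\ge2}g_je_j .$$
Since $\theta\notin K_0$, every monomial of $Q$ occurs in $\theta Q-g_1$. Thus $\deg(\theta Q-g_1)\ge\deg Q$.

The tail of the series gives $\nu_v(z)\le\lambda\deg Q-\lambda$. Lemma 6, with $T=\{v\}$ and $i=1$, yields
$$\lambda\deg Q\le\lambda\deg Q-\lambda+3\varepsilon\kappa,$$
a contradiction.

It remains to check that the stated morphic words are compressible. Let $s$ be a letter-to-letter image of $\lim\psi^k(a)$, where $|\psi^k(a)|\ge g^k$ for some $g>1$ and all large $k$. Choose $c$ so that $\psi^c(a)$ contains every letter of the fixed point, and fix $t>c$.

Put $N=|\psi^{k+t}(a)|$. The word $\psi^{k+t}(a)$ is a concatenation of $|\psi^t(a)|$ factors of $\psi^{k+c}(a)$. Hence
$$P_s(N,L)\le|\psi^{k+c}(a)|+|\psi^t(a)|\,L.$$
By exponential growth, the first term is at most $g^{-(t-c)/2}N$ for infinitely many $k$. Take $t$ large and then $\eta$ small. ∎

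## 5. Proof of Theorem 1

We may assume $I\subset[0,2]$. Put $r=q/p$.

**Upper bound.** Suppose that $1\le|\xi|\le X$ and that $\xi\beta^n=x_n+y_n$, with $x_n\in\mathbb Z$ and $y_n\in I$, for $0\le n\le N'$. Let $W=s_0\cdots s_{N'-1}$ be given by (1).

We use a standard balance argument (compare [LZ2, §3]). For two factors of $W$ of length $l$,
$$\sum_{j<l}(s_{m+j}-s_{n+j})r^j=p(y_m-y_n)-r^lp(y_{m+l}-y_{n+l})\le1+r^l.$$
Taking $l=1$ shows that $W$ uses at most two consecutive integers. Rename them $0$ and $1$. The words $1U1$ and $0U0$ cannot both occur, since that would give $1+r^{l-1}\le1+r^l$.

Consequently, at most one factor of each length can be followed by both letters. Otherwise, the longest common suffix $U$ of two such factors would give both $0U0$ and $1U1$. It follows that $F_L(W)\le L+1$.

Take $C=2p$, and choose $m=m(p,q)$ with $\beta^m\ge2C+2$. If $N'>m$, then $2C\le|x_m|\le\beta^mX+2$. Apply Proposition 7 to $x_m,\dots,x_{N'}$, with $N=N'-m$ and $\eta=\varepsilon$. Either $N<N_0$, or
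$$N\log q\le\log X+\varepsilon(2\log p+1)N+O_{p,q}(1).$$
Since $\varepsilon$ is arbitrary, this proves the upper bound, uniformly in $I$. For any $\xi\ne0$, applying it to $\xi\beta^j$ for all large $j$ gives infinitely many exits.

**Lower bound.** Fix $N$ and any $y_N\in I$. Since $pI$ is a closed interval of length 1, we can successively choose integers $s_{N-1},\dots,s_0$ such that $y_n=(s_n+qy_{n+1})/p\in I$.

Choose an integer $x_0$ with $1\le x_0\le q^N$ and
$$p^Nx_0+c(s_0\cdots s_{N-1})\equiv0\pmod{q^N}.$$
Reducing modulo $q^n$ shows that $x_n=(p^nx_0+c(s_0\cdots s_{n-1}))/q^n$ is an integer for every $n\le N$. The number $\xi=x_0+y_0$ lies in $[1,q^N+2]$ and satisfies $\xi\beta^n=x_n+y_n\in I+\mathbb Z$ for $0\le n\le N$. ∎

## 6. Renormalization and the proof of Theorem 2

Infinite words are ordered lexicographically. For a bounded integer word $s$, define its hull
$$H(s)=\{v\in\mathbb Z^{\mathbb N}:\ \inf_n\sigma^ns\le\sigma^mv\le\sup_n\sigma^ns\ \text{ for all }m\}.$$
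The infimum and supremum belong to the orbit closure of $s$.

**Lemma 8.** *If $X_I$ has zero entropy and $s\in X_I$, then $H(s)\subset X_I$.*

*Proof.* Suppose $|I|\ge1/q$. Then each $y\in I$ admits an integer $a$ with $(py-a)/q\in I$, so $\pi(X_I)=I$. A cylinder of length $n$ in $X_I$ has image of diameter at most $\beta^{-n}|I|$. Hence $X_I$ has at least $\beta^n$ words of length $n$, a contradiction. Therefore $|I|<1/q$.

Let $v\in H(s)$, and put $\Delta=\sup_m\operatorname{dist}(\pi(\sigma^mv),I)<\infty$. The word $b=\sup_n\sigma^ns$ lies in $X_I$. If $\sigma^mv<b$, with first difference at index $j$, then
$$\pi(\sigma^mv)-\pi(b)\le\beta^{-j}\Bigl(-\frac1p+\frac{|I|+\Delta}{\beta}\Bigr)\le\frac\Delta\beta .$$
Thus $\pi(\sigma^mv)\le\max I+\Delta/\beta$ for all $m$. The same argument at the lower end gives $\Delta\le\Delta/\beta$. Hence $\Delta=0$. ∎

For an aperiodic binary word $u$, put
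$$\alpha(u)=\inf\{\sigma^{n+1}u:u_n=1\},\qquad\omega(u)=\sup\{\sigma^{n+1}u:u_n=0\},$$
$$\Sigma(u)=\{v\in\{0,1\}^{\mathbb N}:\ \alpha(u)\le\sigma^mv\le\omega(u)\text{ for all }m\}.$$
Call $u$ **tame** if it is aperiodic and $\Sigma(u)$ has zero entropy. Note that $\Sigma(\sigma^nu)\subset\Sigma(u)\subset H(u)$. Define the difference word $Du$ by $(Du)_n=u_{n+1}-u_n$.

**Lemma 9.** *Let $s$ be aperiodic and let $H(s)$ have zero entropy. After subtracting a constant from all letters, $s$ equals $u$ or $Du$ for some tame word $u$.*

*Proof.* If the extreme letters of $s$ differ by at least 3, then $H(s)$ contains the full shift on two intermediate letters, which is impossible. If they differ by 1, take $u=s$ after translation.

In the remaining case, normalize the extreme letters to $\pm1$. Suppose $10^j1$ occurs for some $j\ge0$. Then every concatenation of $0^{j+1}1$ and $0^{j+2}1$ lies in $H(s)$, giving positive entropy. The same argument applies with $-1$ in place of $1$. Hence the nonzero letters alternate in sign, and $s=Du$ for an aperiodic binary word $u$.

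The map $D$ is increasing on words with a given first letter. Let $v\in\Sigma(u)$. If a shift of $v$ is $0w$, then $w\le\omega(u)$. Since $0\omega(u)$ lies in the orbit closure of $u$,
$$D(0w)\le D(0\omega(u))\le\sup_n\sigma^ns.$$
Also $D(0w)>\inf_n\sigma^ns$, because the latter word begins with $-1$. Shifts beginning with 1 are symmetric.

Thus $D(\Sigma(u))\subset H(s)$. Since $D$ is at most two-to-one on finite words, $u$ is tame. ∎

We use the substitutions
$$\varphi_0:\ 0\mapsto0,\ 1\mapsto10;\qquad\varphi_1:\ 0\mapsto01,\ 1\mapsto1;\qquad\varphi_2:\ 0\mapsto01,\ 1\mapsto10.$$
Up to conjugation, these are the Farey substitutions $U_0,U_1$ and the operator $01\,\bullet$ of [KP].

**Lemma 10.** *Every tame word can be written $u=x^i\varphi(u')$, where $x$ is a letter, $i\ge0$, $\varphi\in\{\varphi_0,\varphi_1,\varphi_2\}$ and $u'$ is tame. If $\varphi=\varphi_0$, then $x=1$ and $u'$ begins with $0$. If $\varphi=\varphi_1$, then $x=0$ and $u'$ begins with $1$.*

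*Proof.* Suppose $011$ does not occur in $u$. Remove the initial run of 1s, if any. The remainder begins with 0 and contains no $11$, so it is $\varphi_0(u')$ with $u'$ beginning with 0. If $100$ does not occur, argue symmetrically with $\varphi_1$.

Suppose both occur. Then $\alpha(u)$ begins with $00$ and $\omega(u)$ begins with $11$. Remove all but the last letter of the initial run of $u$. This leaves a word $\tilde u$ beginning with $01$ or $10$.

Suppose $\tilde u$ contains $11(01)^j1$ for some $j\ge0$. The run of 1s containing the start of this factor is preceded by 0. Since $1w\ge w$ for every binary word $w$, the word $\omega(u)$ is at least some word beginning with $11(01)^j1$.

Consider any concatenation of $(01)^{j+1}1$ and $(01)^{j+2}1$. It contains no $00$, and each $11$ in it is followed by $(01)^j0$. It therefore lies in $\Sigma(u)$, contradicting zero entropy. By symmetry, $\tilde u$ does not contain $00(10)^j0$ either.

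So the occurrences of $00$ and $11$ in $\tilde u$ alternate. They therefore all start at positions of the same parity. Hence $\tilde u$ or $\sigma\tilde u$ has the form $\varphi_2(u')$.

In all cases $u'$ is aperiodic. To see that it is tame, put $a=\alpha(u')$ and $b=\omega(u')$. Each $\varphi$ is increasing and continuous. Applying it to the shifts of $u'$ gives the bounds below. In the last column, $w$ denotes a shift of $v$.

| $\varphi$ | upper bound for $\alpha(\varphi u')$ | lower bound for $\omega(\varphi u')$ | possible shifts of $\varphi(v)$ |
|---|---|---|---|
| $\varphi_0$ | $0\varphi(a)$ | $\varphi(b)$ | $\varphi(w),\ 0\varphi(w)$ |
| $\varphi_1$ | $\varphi(a)$ | $1\varphi(b)$ | $\varphi(w),\ 1\varphi(w)$ |
| $\varphi_2$ | $0\varphi(a)$ | $1\varphi(b)$ | $\varphi(w),\ 0\varphi(w),\ 1\varphi(w)$ |

Since $0z\le z\le1z$ for every binary word $z$, the table gives
$$\varphi(\Sigma(u'))\subset\Sigma(\varphi u')\subset\Sigma(u).$$
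The substitution $\varphi$ is injective on finite words and at most doubles their length. Hence $\Sigma(u')$ has zero entropy. ∎

**Lemma 11.** *If $u$ is tame, then $u$ and $Du$ are compressible.*

*Proof.* Iterate Lemma 10. In a run of consecutive $\varphi_0$-steps, letters can be removed only at the first step. Such a run is finite, because any two 1s in an image under $\varphi_0^n$ are more than $n$ apart. The same statements hold for $\varphi_1$, with the letters exchanged.

Merge each maximal run of $\varphi_0$-steps or of $\varphi_1$-steps into one stage. Let each $\varphi_2$-step be its own stage. After $k$ stages we have
$$u=Z_k\,\psi_k(u^{(k)}),\qquad A_k=\psi_k(0),\qquad B_k=\psi_k(1),$$
where $\psi_k$ is the composite substitution and $u^{(k)}$ is tame. In one stage, a power of $A$ or $B$ is appended to $Z$. The pair $(A,B)$ then becomes one of
$$(A,BA^n),\qquad(AB^n,B),\qquad(AB,BA),\qquad\text{with } n\ge1.$$

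Neither of the first two types occurs twice in succession. Hence $|A_kB_k|$ at least doubles every two stages, and
$$N_k:=|Z_k|+|A_kB_k|\ge2^{k/2}.$$
Fix $t\ge1$. There are infinitely many $k$ with
$$N_{k+t}\ge2^{t/3}N_k,\tag{8}$$
since otherwise $N_k=O(2^{k/3})$.

The word $u^{(k+t)}$ begins with $0^j1$ or $1^j0$ for some $j\ge1$. So $u$ has a prefix $Y$ of the form $Z_{k+t}A_{k+t}^jB_{k+t}$ or $Z_{k+t}B_{k+t}^jA_{k+t}$, and $|Y|\ge N_{k+t}$.

We can build $Y$ from $Z_k,A_k,B_k$ by at most $4t+3$ operations. Each operation forms a product of two words already built, or a power of one. The three starting words have at most $N_k$ factors of length $L$ in total. Each operation creates at most $L$ new factors, since a new factor crosses a junction and is determined by the position of the first junction inside it.

For $k$ satisfying (8), for $N=N_{k+t}$, and for every $L\ge1$, we obtain
$$P_u(N,L)\le2^{-t/3}N+(4t+3)L.$$
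Also $P_{Du}(N,L)\le P_u(N,L+1)+1$. Taking $t$ large and then $\eta$ small proves both assertions. ∎

**Proof of Theorem 2.** Suppose $\xi\beta^n\in I+\mathbb Z$ for all large $n$. After replacing $\xi$ by some $\xi\beta^m$, this holds for all $n\ge0$. The carry word $s$ from (1) then lies in $X_I$.

If $s$ is eventually periodic, it is compressible. Otherwise, Lemmas 8, 9 and 11 show that it is compressible. But $(x_n)$ is unbounded because $\xi\neq0$. This contradicts Theorem 3. ∎

## 7. Two further boundary cases

Put $r=q/p$.

**Negative ratios.** Lu and Zheng [LZ1] proved that, for $\xi\neq0$, the sequence $\xi(-p/q)^n$ cannot stay modulo 1 in an interval of length less than $(r+r^2-r^3)/q$. In [LZ2] they raise the case of equality.

They prove there that, if $s$ is an aperiodic bounded integer word and all sums $\sum_{j\ge0}s_{n+j}(-r)^{j+1}$ lie in an interval of length $r+r^2-r^3$, then $s$ has a special form. After a constant is added to its letters and an initial run is removed, it is a Sturmian word with every letter doubled.

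For the carry word of $\xi(-p/q)^n$, these sums equal $qy_n$. In the case of equality, the carry word would therefore be eventually periodic or of this special form. Either way it has complexity $O(L)$, contradicting Theorem 3. Hence *intervals of length exactly $(r+r^2-r^3)/q$ are also impossible.*

**The Thue–Morse interval.** Put
$$G(r)=\prod_{j\ge0}(1-r^{2^j}),\qquad\tau=\frac{1-(1-r)G(r)}{2q},\qquad I=[-\tau,\tau].$$
For $\beta=3/2$ we have $\tau=0.2381\ldots$. Dubickas [D1] proved $\limsup\|\xi\beta^n\|\ge\tau$, where $\|\cdot\|$ is the distance to the nearest integer. We show that Theorem 2 applies to the closed interval $I$ itself.

Let $t$ be the Thue–Morse word, $\epsilon_n=(-1)^{t_n}$, and $E_n(r)=\epsilon_n\sum_{j\ge0}\epsilon_{n+j}r^j$. Then
$$E_0=G,\qquad E_{2n}(r)=(1-r)E_n(r^2),\qquad E_{2n+1}(r)\ge1-\frac r{1+r}\ge G(r).$$
By induction, $G(r)\le E_n(r)\le1/(1-r)$. Since
$$\pi(\sigma^nDt)=\epsilon_n\,\frac{1-(1-r)E_n(r)}{2q},$$
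the aperiodic words $\pm Dt$ lie in $X_I$ and map to the endpoints $\pm\tau$.

As $|I|<1/q$, the map $\pi$ is strictly increasing on $X_I$. So all shifts of a word in $X_I$ lie between $-Dt$ and $Dt$. After adding 1 to each letter, these inequalities define the shift associated with the Komornik–Loreti constant for three digits, which has zero entropy [KKL]. Theorem 2 therefore gives, for every $\xi\neq0$,
$$\|\xi\beta^n\|>\tau\quad\text{for infinitely many }n.$$

## References

- [AB] B. Adamczewski, Y. Bugeaud, *On the complexity of algebraic numbers I*, Ann. of Math. 165 (2007), 547–565; *Dynamics for β-shifts and Diophantine approximation*, Ergodic Theory Dynam. Systems 27 (2007), 1695–1711.
- [AF] B. Adamczewski, C. Faverjon, *Méthode de Mahler : relations linéaires, transcendance et applications aux nombres automatiques*, Proc. London Math. Soc. 115 (2017).
- [AFS] S. Akiyama, C. Frougny, J. Sakarovitch, *Powers of rationals modulo 1 and rational base number systems*, Israel J. Math. 168 (2008).
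- [AEV] M. Andrieu, S. Eliahou, L. Vivion, *A normality conjecture on rational base number systems*, arXiv:2510.11723.
- [BG] E. Bombieri, W. Gubler, *Heights in Diophantine Geometry*, Cambridge University Press, 2006.
- [Bu] Y. Bugeaud, *Linear mod one transformations and the distribution of fractional parts $\{\xi(p/q)^n\}$*, Acta Arith. 114 (2004), 301–311.
- [CZ] P. Corvaja, U. Zannier, *Finiteness of integral values for the ratio of two linear recurrences*, Invent. Math. 149 (2002).
- [D1] A. Dubickas, *On the distance from a rational power to the nearest integer*, J. Number Theory 117 (2006).
- [D2] A. Dubickas, *Powers of a rational number modulo 1 cannot lie in a small interval*, Acta Arith. 137 (2009), 233–239.
- [D3] A. Dubickas, *On integer sequences generated by linear maps*, Glasgow Math. J. 51 (2009).
- [D4] A. Dubickas, *Fractional parts of powers of large rational numbers*, Discrete Math. 342 (2019).
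- [FLP] L. Flatto, J. C. Lagarias, A. D. Pollington, *On the range of fractional parts $\{\xi(p/q)^n\}$*, Acta Arith. 70 (1995), 125–147.
- [KKL] V. Komornik, D. Kong, W. Li, *Hausdorff dimension of univoque sets and Devil's staircase*, Adv. Math. 305 (2017).
- [KSZ] V. Komornik, W. Steiner, Y. Zou, *Unique double base expansions*, arXiv:2209.02373.
- [KP] D. Kong, D. Pu, *Phase transitions on periodic orbits in β-transformation with a hole at zero*, arXiv:2602.05438.
- [LOW] F. Luca, J. Ouaknine, J. Worrell, *On the transcendence of a series related to Sturmian words*, arXiv:2204.08268.
- [LZ1] Q. Lu, W. Zheng, *Fractional parts of powers of negative rationals*, arXiv:2603.16794.
- [LZ2] Q. Lu, W. Zheng, *Alternating geometric progressions modulo one and Sturmian words*, arXiv:2603.22045.
- [Ma] K. Mahler, *An unsolved problem on the powers of 3/2*, J. Austral. Math. Soc. 8 (1968), 313–321.
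- [Ng] Q.-K. Nguyen, *Transcendence and measures via the refined Diophantine exponent*, arXiv:2605.30606.
- [RV] M. Ru, P. Vojta, *Schmidt's subspace theorem with moving targets*, Invent. Math. 127 (1997).
- [SS] J. Seo, W. Steiner, *Transcendence of dendric beta-expansions with pure discrete spectrum*, arXiv:2610.00856.
- [St1] R. Stephan, *Superlinear complexity of the $(3/2)^n$ steering word*, arXiv:2607.11648.
- [St2] R. Stephan, *Transcendence criteria for the minimal word of the rational base 3/2*, arXiv:2609.19007.
- [St3] R. Stephan, *The exponent 1/4 in three complexity bounds: integer bases, continued fractions, and the $(3/2)^n$ steering word*, arXiv:2610.30937.
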